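\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\bfP}{\mathbb{P}}
\newcommand{\cQ}{\overline{\mathbb{Q}}}
\newcommand{\ve}{\varepsilon}
\newcommand{\mc}{\mathcal}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Nrd}{Nrd}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem*{con}{Conjecture}

\begin{document}

\title{Counting Rational Points on Intersections of Two Quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X\subset\bfP^5$ be a smooth intersection of two quadrics over $\Q$
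which contains no line defined over $\Q$. We show that $X$ has
$$
O(B^{2+\ve})
$$
rational points of height at most $B$, for any $\ve>0$. This is the
exponent predicted by Batyrev and Manin. The proof treats $X$ as a moduli
space of twisted vector bundles on a curve of genus $2$, and it gives the
predicted upper bound for such moduli spaces in every genus $g\geq 2$.
\end{abstract}

\section{Introduction}\label{intro}

Let $n\geq 5$, and let $F_1,F_2\in\Z[x_1,\ldots,x_n]$ be quadratic forms
defining a smooth complete intersection $X\subset\bfP^{n-1}$. Given
$U\subseteq X$, we write $N_U(B)$ for the number of rational points on $U$
of height at most $B$. The anticanonical bundle of $X$ is $\mc O(n-4)$, so
that the conjectures of Batyrev and Manin \cite{bm} contain the following
statement.

\begin{con}
For any $\ve>0$ there is a non-empty Zariski open set $U\subseteq X$ such
that
$$
N_U(B)=O(B^{n-4+\ve}).
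$$
\end{con}

The exponent is expected to be best possible whenever $X(\Q)$ is non-empty.
Our implied constants are allowed to depend on $\ve$, and on the varieties,
bundles and metrics under discussion. They never depend on $B$ or on the
rational points being counted.

The circle method gives an asymptotic formula when $n$ is large. Birch
\cite{birch} needed $n\geq 13$, Munshi \cite{munshi} reduced this to
$n\geq 11$, and Li, Rydin Myerson and Vishe \cite{lmv} have reached
$n\geq 10$. For $n<8$ the expected number of points is smaller than the
typical size $B^{n/2}$ of the relevant exponential sum, and much less is
known.

We shall consider the case $n=6$, in which $X$ is a threefold of degree
$4$. Here the work of Broberg and Salberger \cite{bs} gives
$N_X(B)\ll B^{3+\ve}$. This is an instance of the dimension growth
conjecture, which was completed for three-dimensional hypersurfaces by
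Browning and Heath-Brown \cite{bhb}, and proved for every fixed variety by
Salberger \cite{sal}. The exponent naturally associated with the
determinant method on a threefold of degree $4$ is
$4/4^{1/3}=2.519\ldots$, which is still well short of the conjecture. Our
main result reaches the conjectured exponent.

\begin{thm}\label{main}
Let $X\subset\bfP^5$ be a smooth complete intersection of two quadrics
over $\Q$, containing no line defined over $\Q$. Then for any $\ve>0$ we
have
$$
N_X(B)=O(B^{2+\ve}).
$$
\end{thm}

No subvariety has to be removed, although $X$ is a union of lines over
$\cQ$. By work of Hassett and Tschinkel \cite{ht}, and of Benoist and
Wittenberg \cite{bw}, the hypothesis says precisely that $X$ is not
rational over $\Q$. It is often easy to check. It holds, for example, if
$F_1$ has signature $(5,1)$, since $X$ then contains no real line. As far
as we know, the estimate has not appeared for any such $X$ having a
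rational point. We prove no lower bound, and we do not treat threefolds
that contain a rational line.

Theorem \ref{main} is the case $g=2$ of a result about moduli spaces. Let
$C$ be a smooth projective geometrically connected curve over $\Q$, of
genus $g\geq 2$, and let $\alpha\in\Br(C)$. Since $\Br(C_{\cQ})=0$, a
vector bundle twisted by $\alpha$ becomes an ordinary vector bundle over
$\cQ$. We say that a smooth projective variety $X$ over $\Q$ is an
\emph{$\alpha$-twisted moduli space} if $X\times C$ carries a bundle
$\mc U$ of rank $2$, twisted by the pull-back of $\alpha$, with the
following property. Over $\cQ$, the map $x\mapsto\mc U_x$ identifies $X$
with the moduli space of stable bundles of rank $2$ on $C$ having a fixed
determinant of odd degree. Such an $X$ is a Fano variety of dimension
$3g-3$, by Ramanan \cite{ram}.

\begin{thm}\label{moduli}
Let $X$ be an $\alpha$-twisted moduli space with $\alpha\neq 0$. Then for
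any $\ve>0$ there are $O(B^{1+\ve})$ points of $X(\Q)$ whose anticanonical
height is at most $B$.
\end{thm}

The proof replaces the points of $X$ by ideals in a sheaf of quaternion
algebras, and sorts these according to their norms. Let $\mc A$ be an
Azumaya algebra of rank $4$ on $C$, and let $Q_m$ be the variety of right
ideals $I\subseteq\mc A$ for which $\mc A/I$ has finite length $2m$. The
reduced norm of $I$ is an effective divisor $\nu(I)$ of degree $m$, and we
obtain a morphism
$$
\nu:Q_m\rightarrow C^{(m)}
$$
to the symmetric power. We call $I$ \emph{primitive} if it is not contained
in $\mc A(-E)$ for any effective divisor $E\neq 0$. The spaces
$$
\mc G_I=H^0(C,\mc A/I),\qquad \mc R_D=H^0(C,\mc O_D)
$$
are the fibres of vector bundles $\mc G$ on $Q_m$ and $\mc R$ on $C^{(m)}$.
Once metrics are chosen, each fibre $F$ over a rational point becomes a
lattice in a normed real vector space. We write $\theta(F)$ for the number
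of lattice points in the unit ball, and $\vol(F)$ for the volume of this
ball divided by the determinant of the lattice.

\begin{thm}\label{fibre}
Let $m,a\geq 1$ and $\ve>0$ be fixed, and let $H$ be a height on $Q_m$
attached to a projective embedding. Then uniformly for $B\geq 2$ and
$D\in C^{(m)}(\Q)$ we have
$$
\sum_I\frac{1}{\theta(\mc G_I)}\ll\frac{B^{\ve}}{\vol(\mc R_D)},
$$
where the sum is over primitive $I\in Q_m(\Q)$ with $\nu(I)=D$ and
$H(I)\leq B^a$.
\end{thm}

Let us indicate how this leads to Theorem \ref{moduli}. A point of
anticanonical height $B$ determines a lattice of homomorphisms into
$\mc A$. Its rank is about $2m$, and its determinant is $B^{1/2}$, however
large we take $m$ to be. The image of a shortest homomorphism is an ideal
$I$, whose norm $D$ has height at most about $B^{1/(2m)}$. This leaves about
$B^{1/2}$ possibilities for $D$. The ideals of norm $D$ correspond to points
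on a projective line over the algebra $\mc R_D$. This algebra typically has
discriminant about $B$, which is too large for the points to be counted
asymptotically. Theorem \ref{fibre} counts them with a weight instead.
Serre duality expresses the weight in terms of short homomorphisms, and
there are few of these because we began with a shortest one. Thus each $D$
accounts for about $B^{1/2}$ points. The losses amount to $B^{O(1/m)}$, and
we let $m$ be large.

Several ingredients are classical. The study of vector bundles by means of
their embeddings in a fixed bundle goes back to Weil's matrix divisors; see
Bifet, Ghione and Letizia \cite{bgl}. The moduli interpretation of
$X\subset\bfP^5$ is due to Newstead \cite{new} and to Narasimhan and
Ramanan \cite{nr}, and its twisted form is studied in \cite{ggl} and
\cite{ip}. The proof of Theorem \ref{fibre} is an unfolding argument of the
type used for Siegel's mass formula. Its local input is a form of
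Harish-Chandra's bound for orbital integrals, which we derive from
\cite{aa}, \cite{cgh} and \cite{reiser}.

\section{Preliminaries}\label{pre}

By a \emph{normed space} we mean a finite-dimensional vector space $F$ over
$\Q$, with a norm $\|\cdot\|_v$ on $F_v=F\otimes\Q_v$ for each place $v$.
The $p$-adic norms are required to be those defined by a single lattice in
$F$. The quantities $\theta(F)$ and $\vol(F)$ refer to this lattice and the
real norm. Equivalently, $\theta(F)$ is the number of vectors in $F$ of
norm at most $1$ at every place. Similarly $\vol(F)$ is the measure of the
product of the unit balls, for the Haar measure giving $F_\A/F$ measure
$1$, where $\A$ is the ring of ad\`eles of $\Q$.

If $\lambda_1\leq\cdots\leq\lambda_r$ are the successive minima of $F$,
then the geometry of numbers gives
\begin{equation}\label{mink}
\theta(F)\asymp\prod_{i=1}^r\max(1,\lambda_i^{-1}),\qquad
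\vol(F)\asymp\prod_{i=1}^r\lambda_i^{-1}.
\end{equation}
By Mahler's theorem the successive minima of the dual $F^\vee$ have the
same orders of magnitude as the $\lambda_i^{-1}$. Hence
\begin{equation}\label{dual}
\theta(F)\asymp\vol(F)\,\theta(F^\vee).
\end{equation}
If finitely many given norms are altered by bounded factors, then
$\theta(F)$ and $\vol(F)$ change by bounded factors.

Let $\mc F$ be a vector bundle on a projective variety $Y$ over $\Q$. A
\emph{metric} on $\mc F$ consists, for each $v$, of a continuous family of
norms on the fibres over $Y(\Q_v)$, coming from an integral model for all
but finitely many $v$. Every bundle below is given a metric. By
compactness, two metrics agree at almost all places and have bounded ratio
at the others. We write $H_L$ for the multiplicative height attached to
$L\in\Pic(Y)\otimes\Q$, and $H$ for a height attached to a projective
embedding.

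\begin{lem}\label{bundles}
The following estimates hold for $y\in Y(\Q)$.
\begin{enumerate}
\item[(i)] We have $\vol(\mc F_y)\asymp H_{\det\mc F}(y)$. The successive
minima of $\mc F_y$, and their reciprocals, are $\ll H(y)^{O(1)}$.
\item[(ii)] Suppose that a fixed homomorphism $\mc F\rightarrow\mc F'$ is
injective on the fibre at $y$. Then $\theta(\mc F_y)\ll\theta(\mc F'_y)$.
If the ranks are equal, then also $\vol(\mc F_y)\ll\vol(\mc F'_y)$.
\item[(iii)] Given an exact sequence of vector bundles
$$
0\rightarrow\mc O^b\rightarrow\mc F\rightarrow\mc F'\rightarrow\mc O^c
\rightarrow 0,
$$
we have $\theta(\mc F'_y)\ll\theta(\mc F_y)$.
\end{enumerate}
\end{lem}

\begin{proof}
A fixed homomorphism has bounded operator norm at each place, and norm at
most $1$ at almost all places. This proves (ii). The first part of (i) is
the definition of the height. The second holds because $\mc F(j)$ and
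$\mc F^\vee(j)$ are globally generated for large $j$.

For (iii), let $\mc K$ be the image of $\mc F$ in $\mc F'$. The vectors
counted by $\theta(\mc F'_y)$ have $O(1)$ images in $\Q^c$. On taking
differences we find that $\theta(\mc F'_y)\ll\theta(\mc K_y)$. A vector
counted by $\theta(\mc K_y)$ has a rational lift to $\mc F_y$, and also an
adelic lift of bounded size. These differ by an element of $\A^b$. Since
$\A^b/\Q^b$ is compact, there is a rational lift of bounded size. Thus
$\theta(\mc K_y)\ll\theta(\mc F_y)$.
\end{proof}

We shall use two further standard facts. If a fixed rational map $\phi$ is
regular at $y$, then $H(\phi(y))\ll H(y)^{O(1)}$. If $y$ lies outside a
fixed closed subset of $Y$, then the product of the primes modulo which it
lies in that subset is $\ll H(y)^{O(1)}$.

Our second lemma bounds volumes of fibres. Let $\nu:Q\rightarrow S$ be a
flat morphism of smooth projective geometrically irreducible varieties over
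$\Q$, of relative dimension $d$, and let $Q^\circ$ be its smooth locus. For
$s\in S(\Q_v)$, the metric on $\omega_Q\otimes\nu^*\omega_S^{-1}$ defines a
measure $\tau_v$ on the manifold $Q_s^\circ(\Q_v)$.

\begin{lem}\label{volumes}
Suppose that the fibres of $\nu$ are normal and have rational
singularities. Then for each $v$ the total mass of $\tau_v$ is bounded
independently of $s$. For all large primes $p$, the points of
$Q_s^\circ(\Q_p)$ whose reduction lies outside $Q^\circ$ have measure
$O(1/p)$, uniformly in $s$ and $p$.
\end{lem}

\begin{proof}
Under our hypothesis, the push-forward by $\nu$ of a smooth measure on
$Q(\Q_v)$ has a continuous density. This is \cite[Theorem 3.4]{aa} for
finite $v$, and the main theorem of \cite{reiser} for $v=\infty$. The mass
of $\tau_v$ is therefore bounded outside a null set of points $s$. It is
also a lower semi-continuous function of $s$, being the supremum of the
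fibre integrals of continuous functions $0\leq\phi\leq 1$ with compact
support in $Q^\circ(\Q_v)$. Hence it is bounded everywhere.

Let $N_j$ be the number of points of $Q(\Z/p^j\Z)$ lying over the
reduction of $s$. According to \cite[Theorem A]{cgh} we have
$$
p^{-jd}N_j=p^{-d}N_1+O(1/p),
$$
uniformly in $p$, $j$ and $s$. The left side is the mean value of the above
density on a ball of radius $p^{-j}$ about $s$. It follows that $\tau_p$
has mass at most $p^{-d}N_1+O(1/p)$. All but $O(p^{d-1})$ of the points
counted by $N_1$ lie in $Q^\circ$, and by Hensel's lemma each of these
accounts for measure $p^{-d}$. Subtracting their contribution gives the
result.
\end{proof}

\section{Deduction of Theorem \ref{main}}\label{deduction}

Let $X\subset\bfP^5$ be as in Theorem \ref{main}. We may suppose that
$X(\Q)$ is non-empty. Let $\Pi$ be the variety of pairs consisting of a
quadric in the pencil spanned by $F_1,F_2$ and a plane contained in that
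quadric. The map $\Pi\rightarrow\bfP^1$ factors through the curve of genus
$2$ given by
$$
C:\quad y^2=-\det(F_1+tF_2),
$$
and $\Pi\rightarrow C$ is a Severi--Brauer scheme of relative dimension
$3$. Let $\alpha\in\Br(C)$ be its class, so that $\Pi=\bfP(\mc S)$ for an
$\alpha$-twisted bundle $\mc S$ of rank $4$.

In each geometric fibre of $\Pi\rightarrow C$, the planes through a given
point of $X$ form a line. The incidence variety in $X\times\Pi$ is
therefore $\bfP(\mc U)$, where $\mc U$ is a subbundle of rank $2$ in the
pull-back of $\mc S$ to $X\times C$. Newstead's theorem \cite{new} states
that over an algebraically closed field of characteristic zero, the map
$x\mapsto\mc U_x$ identifies $X$ with the moduli space of stable bundles of
rank $2$ with fixed odd determinant. Thus $X$ is an $\alpha$-twisted moduli
space. Its anticanonical height is the square of the usual height. Hence
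Theorem \ref{main} follows from Theorem \ref{moduli} and the next lemma,
which is well known.

\begin{lem}\label{line}
If $X(\Q)$ is non-empty and $\alpha=0$, then $X$ contains a line defined
over $\Q$.
\end{lem}

\begin{proof}
The form $F_1+tF_2$ is isotropic over $\Q(t)$, so it is the orthogonal sum
of a hyperbolic plane and a quaternary form $q$. If $d=\det q$, then
$\Q(C)=\Q(t)(\sqrt d)$. Since $\alpha=0$, the generic fibre of
$\Pi\rightarrow C$ has a rational point, so that $q$ is hyperbolic over
$\Q(C)$.

Suppose that $q$ were anisotropic over $\Q(t)$. It would then have an
orthogonal summand $c(u^2-dv^2)$, by \cite[Chapter VII, Theorem 3.1]{lam}.
The complementary summand would have determinant $-1$ and would be
isotropic, which is a contradiction. Hence $F_1+tF_2$ vanishes on a
subspace of dimension $2$ over $\Q(t)$. By Amer's theorem \cite{amer},
$F_1$ and $F_2$ then vanish on a common subspace of dimension $2$ over
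$\Q$.
\end{proof}

\section{Geometry of ideals}\label{geometry}

In this section $\mc A$ is any Azumaya algebra of rank $4$ on $C$. We write
$\omega$ for the canonical bundle of $C$, and $f$ for the projection
$Y\times C\rightarrow Y$, whatever the variety $Y$. Pull-backs along
projections will usually be left implicit.

A right $\mc A$-module $\mc W$ on $Y\times C$ is \emph{invertible} if it is
locally free of rank one over $\mc A$. Applying the reduced norm to its
transition functions produces a line bundle $\Nrd\mc W$. For smooth
projective $Y$ we also define
$$
\delta(\mc W)=f_*c_2\big(\mc End_{\mc A}(\mc W)\big)\in\Pic(Y).
$$
This class commutes with pull-back, and is unchanged if $\mc W$ is tensored
with a line bundle. Over $\cQ$ we can write $\mc A=\mc End(W)$ and
$\mc W=\mc Hom(W,\mc F)$, where $W$ and $\mc F$ have rank $2$. Then
$\Nrd\mc W=\det\mc F\otimes(\det W)^{-1}$ and
$\mc End_{\mc A}(\mc W)=\mc End(\mc F)$.

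\begin{lem}\label{grr}
Let $N=c_1(\Nrd\mc W)$. Then in $\Pic(Y)\otimes\Q$ we have
$$
c_1(Rf_*\mc W)=-\tfrac12\delta(\mc W)+f_*\big(\tfrac12N^2-N\cdot\omega\big).
$$
In particular, suppose that $\Nrd\mc W$ is the product of a line bundle $L$
on $Y$ and a line bundle on $C$. If $r=\chi(C,\mc W_y)$, then
$$
c_1(Rf_*\mc W)=-\tfrac12\delta(\mc W)+\tfrac r2L.
$$
The same formulae hold for $\mc W^\vee$, with $N$ and $L$ replaced by their
negatives and with $r=\chi(C,\mc W_y^\vee)$.
\end{lem}

\begin{proof}
We may work over $\cQ$. Up to codimension $2$, the Chern character of
$\mc Hom(W,\mc F)$ is
$$
\big(4-\tfrac12c_2(\mc End\,\mc F)\big)e^{N/2}
=4+2N+\tfrac12\big(N^2-c_2(\mc End\,\mc F)\big).
$$
The relative Todd class is $1-\omega/2$, so the first formula follows from
the Grothendieck--Riemann--Roch theorem. If the line bundle on $C$ has
degree $e$, then $f_*(\frac12N^2-N\cdot\omega)=(e+2-2g)L$ and
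$r=2e+4-4g$. This gives the second formula. Dualising merely changes the
sign of $N$ in the Chern character.
\end{proof}

We now turn to $Q_m$. Let $\mc I\subseteq\mc A$ be the universal ideal on
$Q_m\times C$. It is an invertible module, and
$\Nrd\mc I=\mc O(-\mc D)$, where $\mc D$ is the pull-back of the universal
divisor on $C^{(m)}\times C$. By Cramer's rule
$\mc A(-\mc D)\subseteq\mc I$. We write $H_\delta$ for the height on $Q_m$
attached to $\delta(\mc I)$, and $Q_m^\circ$ for the open set of primitive
ideals. Every ideal is uniquely of the form $I'(-E)$, with $I'$ primitive
and $E$ effective.

The fibres of $Q_m^\circ$ have a simple description. Let $I$ be a primitive
ideal of norm $D$, over any field of characteristic zero, and put
$$
K=H^0(\mc O_D),\qquad A=H^0(\mc A|_D),\qquad M=H^0(\mc A/I).
$$
Over the algebraic closure we have $I=\mc Hom(W,F)$ with $F\subset W$, and
primitivity means that $W/F\cong\mc O_D$. Hence $M$ is free of rank $2$
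over $K$, and $A$ acts on it as the full ring of $K$-linear endomorphisms.
Such an $A$-module is unique up to isomorphism, since $\Pic(K)=0$. Let
$M^\circ$ be the set of $z\in M$ for which $zA=M$. On associating to $z$
the kernel of the map $b\mapsto zb$ on $\mc A$, we obtain an identification
\begin{equation}\label{pone}
\{\text{primitive ideals of norm }D\}=M^\circ/K^*,
\end{equation}
which is compatible with extension of the ground field.

\begin{lem}\label{quot}
The following statements hold.
\begin{enumerate}
\item[(i)] The morphism $\nu:Q_m\rightarrow C^{(m)}$ satisfies the
hypotheses of Lemma \ref{volumes}. Its relative dimension is $m$, and its
smooth locus is $Q_m^\circ$.
\item[(ii)] The relative tangent bundle of $\nu$ on $Q_m^\circ$ is
$\mc G/\nu^*\mc R$. The resulting isomorphism
$$
\det\mc G\otimes\nu^*(\det\mc R)^{-1}\cong
\omega_{Q_m}^{-1}\otimes\nu^*\omega_{C^{(m)}}
$$
extends to the whole of $Q_m$.
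\item[(iii)] For $I\in Q_m(\Q)$ we have
$\vol(\mc G_I)\ll\vol(\mc R_{\nu(I)})H_\delta(I)^{1/2}$.
\end{enumerate}
\end{lem}

\begin{proof}
Over $\cQ$, the variety $Q_m$ is the Quot scheme of quotients of $W$ of
length $m$. This is smooth, projective and irreducible, of dimension $2m$.
Near a given divisor we may trivialise $W$, and choose an \'etale map to
the affine line which is injective on the support of the divisor. This
reduces the rest of (i) to the case of the trivial bundle on the affine
line.

In that case the Quot scheme is the quotient, by a free action of
$\mathrm{GL}_m$, of the space of triples $(T,u_1,u_2)$. Here $T$ is an
$m\times m$ matrix, and the vectors $u_1,u_2$ generate $\cQ^{\,m}$ under
$T$. The map $\nu$ takes a triple to the characteristic polynomial of $T$.
By Kostant \cite{kos}, the characteristic polynomial map on matrices is
flat with normal fibres, and is smooth exactly at the cyclic matrices. Its
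fibres are locally products of nilpotent cones and smooth varieties, and so
have rational singularities by Hesselink \cite{hes}. This proves (i).

The tangent space to $Q_m$ at $I$ is $\Hom_{\mc A}(I,\mc A/I)$.
Restricting homomorphisms from $\mc A$ to $I$ therefore gives a map from
$\mc G$ to the tangent bundle. Up to sign, this is the derivative of the
map from $M^\circ$ to the fibre in (\ref{pone}). It thus identifies the
tangent space of the fibre with $M/Kz$. The complement of $Q_m^\circ$ is
the image of $C\times Q_{m-2}$, which has codimension $3$ if it is
non-empty. Hence the isomorphism of line bundles extends, and (ii) follows.

Finally, Lemma \ref{grr} with $N=-\mc D$ gives
$$
c_1(\mc G)=\tfrac12\delta(\mc I)
-f_*\big(\tfrac12\mc D^2+\mc D\cdot\omega\big),
$$
while the Grothendieck--Riemann--Roch theorem for $\mc O_{\mc D}$ gives
$$
c_1(\nu^*\mc R)=-f_*\big(\tfrac12\mc D^2+\tfrac12\mc D\cdot\omega\big).
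$$
The difference is $\frac12\delta(\mc I)-\frac12f_*(\mc D\cdot\omega)$. The
class $f_*(\mc D\cdot\omega)$ is the pull-back of an ample class on
$C^{(m)}$, so that its height is $\gg 1$. Part (iii) now follows from Lemma
\ref{bundles}(i).
\end{proof}

\section{Proof of Theorem \ref{fibre} --- the local measures}\label{local}

We shall surround each ideal by an adelic neighbourhood of measure
$\gg B^{-\ve}$, and show that the overlaps are controlled by
$\theta(\mc G_I)$. It will then remain to bound the measure of the union.

Let $\mc P$ be the set of ideals in Theorem \ref{fibre}. We may assume that
it is non-empty, so that $H(D)\ll B^{O(1)}$. Define $K$, $A$ and $M$ as in
(\ref{pone}), and choose a representative $z_I\in M^\circ$ for each
$I\in\mc P$. Let $Y$ be the fibre of $Q_m^\circ$ over $D$. The divisor $D$
may be reducible or non-reduced, so that $K$ need not be a field.

We are free to choose convenient metrics. The algebra $A$ is the fibre at
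$D$ of the bundle of algebras $f_*(\mc A|_{\mc D})$ on $C^{(m)}$. Starting
from any metric on this bundle, we pass to the operator norm for left
multiplication. The new metric satisfies
$$
\|1\|_v=1,\qquad \|bb'\|_v\leq\|b\|_v\|b'\|_v.
$$
We give the subbundle $\mc R$ the induced metric, and $\mc G$ the quotient
metric. Write $R_v\subset K_v$ and $\fA_v\subset A_v$ for the unit balls.
They are rings when $v$ is finite. The fibre of $\mc G$ at the point
represented by $z\in M_v^\circ$ may be identified with $M_v$, by sending
the class of $1$ to $z$. Its unit ball is then $z\fA_v$.

Let $dz$ and $du$ be additive Haar measures on $M_v$ and $K_v$, and let
$|u|_v$ be the modulus of multiplication by $u$ on $K_v$. Consider the
measures
\begin{equation}\label{measures}
d\mu_v(z)=\frac{dz}{dz(z\fA_v)}\quad\text{on }M_v^\circ,\qquad
\frac{du}{du(R_v)\,|u|_v}\quad\text{on }K_v^*.
\end{equation}
The first is invariant under $K_v^*$, and the second is a Haar measure. By
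Lemma \ref{quot}(ii), their quotient is a measure $\tau_v$ on $Y(\Q_v)$ of
the type considered in Lemma \ref{volumes}.

Fix a finite set of places $\Sigma$, containing $\infty$ and independent of
$D$. We take it so large that $C$, $\mc A$, $Q_m$ and the universal objects
have good reduction outside $\Sigma$, that the metrics there come from the
models, and that the second part of Lemma \ref{volumes} applies.

Let $p\notin\Sigma$. Then $R_p$ is the ring of functions on the closure of
$D$ over $\Z_p$. The ring $\fA_p$ is an Azumaya algebra over $R_p$, and is
therefore isomorphic to $\mathrm M_2(R_p)$. There are at most $m$ maximal
ideals $\fm$ in $R_p$. We write $q_\fm=\#(R_p/\fm)$ and
$$
\sigma_p=\prod_\fm(1-q_\fm^{-1}).
$$
For $v\in\Sigma$ we put $\sigma_v=1$.

Take $z\in M_p^\circ$ and let $T=z\fA_p$. Each $T/\fm T$ is a non-zero
quotient of $\mathrm M_2(R_p/\fm)$, and so has dimension $2$ or $4$ over
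$R_p/\fm$. We call $z$ \emph{regular} if this dimension is always $2$. This
is equivalent to saying that the corresponding point of $Y(\Q_p)$ has
primitive reduction.

Since $\fA_p$ is semi-local, the generators of the cyclic module $T$ are
exactly the elements of $z\fA_p^*$. The proportion of generators in
$T/\fm T$ is $1-q_\fm^{-2}$ when the dimension is $2$, and
$(1-q_\fm^{-1})(1-q_\fm^{-2})$ when it is $4$. Hence
\begin{equation}\label{gens}
\mu_p(z\fA_p^*)\geq
\begin{cases}
(1-p^{-2})^m,&\text{if $z$ is regular},\\
(1-p^{-2})^m(1-p^{-1})^m,&\text{in all cases}.
\end{cases}
\end{equation}

If $z$ is regular then $T$ is isomorphic to the standard module $R_p^2$.
The regular elements therefore form a single orbit under
$K_p^*\times\fA_p^*$, and the stabiliser of $z\fA_p^*$ in $K_p^*$ is
$R_p^*$. Now $\mu_p(z\fA_p^*)\leq 1$, and $R_p^*$ has measure $\sigma_p$ in
(\ref{measures}). Together with Lemma \ref{volumes}, this shows that
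\begin{equation}\label{masses}
\sigma_p\tau_p(\text{regular points})\leq 1,\qquad
\sigma_p\tau_p(\text{other points})\ll 1/p.
\end{equation}
For $v\in\Sigma$ the same lemma gives $\tau_v(Y(\Q_v))\ll 1$.

\section{Proof of Theorem \ref{fibre} --- the unfolding}\label{global}

Fix $z_0\in M^\circ$, and let $\mathbf M$ be the restricted product of the
$M_v^\circ$ with respect to the sets $z_0\fA_p^*$. It contains $M^\circ$.
Since $z_0$ is regular at almost all primes, (\ref{gens}) shows that the
product measure $\mu=\prod\mu_v$ is defined on $\mathbf M$. We give the
id\`ele group $K_\A^*$ the Haar measure
\begin{equation}\label{haar}
d^*u=\prod_v\frac{du_v}{\sigma_v\,du_v(R_v)\,|u_v|_v}.
\end{equation}
The quotient $\mathbf M/K_\A^*$ is the restricted product of the $Y(\Q_v)$
with respect to the regular points. The quotient measure on it is
$\prod\sigma_v\tau_v$.

Define $U=\prod U_v$, where
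$$
U_p=\fA_p^*\quad(p\notin\Sigma),\qquad
U_p=1+p\fA_p\quad(p\in\Sigma),\qquad
U_\infty=1+\tfrac12\fA_\infty.
$$
For $I\in\mc P$, let $b(I)$ be the product of the primes $p\notin\Sigma$ at
which $z_I$ is not regular. Since $I$ is primitive we have
$b(I)\ll B^{O(1)}$. At each $v\in\Sigma$, the set $z_IU_v$ is a translate
of a fixed multiple of $z_I\fA_v$, and on this set the balls $z\fA_v$ and
$z_I\fA_v$ are comparable. Thus $\mu_v(z_IU_v)\gg 1$, and (\ref{gens})
yields
\begin{equation}\label{nbhd}
\mu(z_IU)\gg\prod_{p\mid b(I)}(1-p^{-1})^m\gg B^{-\ve}.
\end{equation}

Consider the function
$$
\Phi(z)=\sum_{I\in\mc P}\frac{1}{\theta(\mc G_I)}\,
\#\{\kappa\in K^*:z\in\kappa z_IU\}
$$
on $\mathbf M/K^*$. We claim that $\Phi\ll 1$. Among the pairs $(I,\kappa)$
that contribute to $\Phi(z)$, choose one for which $\theta(\mc G_I)$ is
least, and put $w=\kappa z_I$. Any contributing pair $(I',\kappa')$ is
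determined by the rational vector $w'=\kappa'z_{I'}$, and this lies in
$wUU^{-1}$. Hence $w'\in w\fA_p$ for all $p$, and $w'\in 3w\fA_\infty$. The
sets $w\fA_v$ are the unit balls of $\mc G_I$, so there are
$O(\theta(\mc G_I))$ such vectors $w'$. This proves the claim.

Let $\Omega\subset\mathbf M/K^*$ be the union of the images of the sets
$z_IU$. Integrating $\Phi$, and applying (\ref{nbhd}), we obtain
\begin{equation}\label{unfold}
B^{-\ve}\sum_{I\in\mc P}\frac{1}{\theta(\mc G_I)}
\ll\sum_{I\in\mc P}\frac{\mu(z_IU)}{\theta(\mc G_I)}
=\int_{\mathbf M/K^*}\Phi\,d\mu\ll\mu(\Omega).
\end{equation}

We estimate $\mu(\Omega)$ by projecting to $\mathbf M/K_\A^*$.
Multiplication by $U$ does not affect regularity. It follows from
(\ref{masses}) that the image of $\Omega$ has measure
\begin{equation}\label{base}
\ll\sum_{\substack{b\ll B^{O(1)}\\ b\text{ square-free}}}\;
\prod_{p\mid b}\frac{O(1)}{p}\ll B^\ve.
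\end{equation}
The fibres of the projection are principal homogeneous spaces under
$K_\A^*/K^*$, and they are handled by the following result.

\begin{lem}\label{class}
The intersection of $\Omega$ with any fibre has measure
$O(B^\ve/\vol(\mc R_D))$ with respect to $d^*u$.
\end{lem}

\begin{proof}
The lattice $R$ of the normed space $\mc R_D$ is an order in $K$. By Lemma
\ref{bundles}(i), a reduced basis of $R$ consists of elements of real norm
$\ll B^{O(1)}$, and its multiplication table has entries $\ll B^{O(1)}$.
Let $e_1,\ldots,e_s$ be the minimal idempotents of $K$. They are isolated
solutions of $e^2=e$, so their coordinates in this basis have height
$\ll B^{O(1)}$. Let $L_i$ be the residue field of $e_iK$. The image of $R$
in $\prod L_i$ is an order of discriminant $\Delta$, say. The absolute
values of the eigenvalues of an element are bounded by its real norm,
whence $0<|\Delta|\ll B^{O(1)}$.

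For $z\in\mathbf M$, let $\beta_i(z)$ be the measure of
$e_i\prod_v z_v\fA_v$ in $e_iM_\A$, where $e_iM_\A/e_iM$ is given measure
$1$. Then
$$
\beta_i(uz)=|u|_i^2\beta_i(z)\qquad(u\in K_\A^*),
$$
where $|u|_i$ is the modulus of $u$ on $e_iK_\A$. In particular $\beta_i$
is invariant under $K^*$. Multiplication of $z$ by an element of $U$
changes it by a bounded factor.

Now apply Lemma \ref{bundles}(i) to $\mc G_I$. Its lattice is an
$R$-module, on which an element of $R$ acts with operator norm at most its
own norm. The matrix of $e_i$ in a reduced basis of this lattice therefore
has height $\ll B^{O(1)}$. It follows that $\beta_i(z_I)$ and its
reciprocal are $\ll B^{O(1)}$, and the same is then true of $\beta_i$
throughout $\Omega$. So if we choose an origin in the intersection of
$\Omega$ with a fibre, the intersection is contained in
\begin{equation}\label{box}
\{u\in K_\A^*/K^*:\ \log|u|_i=O(\log B)\quad(1\leq i\leq s)\}.
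\end{equation}

Normalise the $du_v$ so that $K_\A/K$ has measure $1$. Then
$\prod du_v(R_v)=\vol(\mc R_D)$. Let $\zeta_p$ be the value at $1$ of the
Euler factor at $p$ of $\prod\zeta_{L_i}$, put $\zeta_\infty=1$, and
consider the Tamagawa measure $\prod\zeta_v\,du_v/|u_v|_v$. The group $K^*$
is the product of $\prod L_i^*$ and a unipotent group, whose ad\`ele class
group has Tamagawa measure $1$. By the class number formula, in the form
given by Tate \cite{tate}, the id\`ele classes of $L_i$ with modulus
between $1$ and $\exp(1)$ have measure $\mathrm{Res}_{1}\,\zeta_{L_i}$.
Landau's bound shows that this residue is $O((\log 3|\Delta|)^m)$. Hence
(\ref{box}) has Tamagawa measure $\ll(\log B)^{O(1)}$.

Finally, $\sigma_p\zeta_p=1$ when $p\notin\Sigma$ and $p\nmid\Delta$, while
$\sigma_p\zeta_p\geq(1-p^{-1})^m$ for every $p$. The measure (\ref{haar})
is therefore $O(B^\ve/\vol(\mc R_D))$ times the Tamagawa measure, and the
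lemma follows.
\end{proof}

Theorem \ref{fibre} follows from (\ref{unfold}), (\ref{base}) and Lemma
\ref{class}, since $\ve$ is arbitrary. We shall apply it in the following
form, in which the ideals are no longer required to be primitive.

\begin{lem}\label{count}
Fix $m,a\geq 1$ and $\ve>0$. For any $D\in C^{(m)}(\Q)$ and any
$T,\Theta>0$, there are $O(T^{1/2}\Theta B^\ve)$ ideals $I\in Q_m(\Q)$ for
which
$$
\nu(I)=D,\qquad H(I)\leq B^a,\qquad H_\delta(I)\leq T,\qquad
\theta(\mc G_I^\vee)\leq\Theta.
$$
\end{lem}

\begin{proof}
For any such $I$, (\ref{dual}) and Lemma \ref{quot}(iii) give
$$
\theta(\mc G_I)\ll\vol(\mc G_I)\Theta\ll\vol(\mc R_D)T^{1/2}\Theta.
$$
The number of primitive ideals is therefore acceptable, by Theorem
\ref{fibre}.

In general write $I=I'(-E)$, with $I'$ primitive. Then $D=\nu(I')+2E$,
which leaves $O(1)$ choices for $E$ and $\nu(I')$. Let $c=\deg E$, and
consider the morphism
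$$
C^{(c)}\times Q_{m-2c}\rightarrow Q_m,\qquad (E,I')\mapsto I'(-E).
$$
It is finite, so that $H(I')\ll B^{O(1)}$. Since $\delta$ is unchanged by
twisting, we have $H_\delta(I')\asymp H_\delta(I)$. Moreover the
surjections $\mc G_I\rightarrow\mc G_{I'}$ form a homomorphism of bundles,
so that $\theta(\mc G_{I'}^\vee)\ll\Theta$ by Lemma \ref{bundles}(ii). We
may now apply the primitive case to $I'$. If $m=2c$ there is only one
$I'$, and this is acceptable because $H_\delta(I)\asymp 1$ forces $T\gg 1$.
\end{proof}

\section{Proof of Theorem \ref{moduli}}\label{final}

We may assume that $X$ has a rational point $x_0$. Put
$$
\mc A=\mc End(\mc U_{x_0}),\qquad \mc V=\mc Hom(\mc U_{x_0},\mc U).
$$
The twists cancel, so these are ordinary sheaves defined over $\Q$. The
first is an Azumaya algebra on $C$ representing $\alpha$, and the second is
an invertible $\mc A$-module on $X\times C$. The module $\mc V_x$
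determines $x$. Since $\alpha\neq 0$, and $\Br(C)$ injects into
$\Br(\Q(C))$, the generic fibre of $\mc A$ is a division algebra.

The bundles $\mc U_x$ all have the same determinant, so that $\Nrd\mc V$ is
the pull-back of a line bundle $L$ on $X$. They are also stable. Hence
$H^0(C,\mc A)=\Q$, and by Serre duality
\begin{equation}\label{vanish}
H^1(\mc V_x\otimes\omega^j)=H^1(\mc V_x^\vee\otimes\omega^j)=0
\qquad(j\geq 2)
\end{equation}
for every geometric point $x$. This applies in particular to
$\mc V_{x_0}=\mc A$.

The tangent bundle of $X$ is $R^1f_*$ of the trace-free part of
$\mc End(\mc U)$. The Grothendieck--Riemann--Roch theorem therefore shows
that $\delta(\mc V)=-K_X$ in $\Pic(X)\otimes\Q$. From now on $H(x)$ denotes
the anticanonical height.

For $k\geq 2$ define
$$
\mc E_k=f_*(\mc V^\vee\otimes\omega^k).
$$
This is a vector bundle of rank $r_k=4(g-1)(2k-1)$, whose fibre at $x$ is
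$\Hom_{\mc A}(\mc V_x\otimes\omega^{-k},\mc A)$. By Lemma \ref{grr} its
first Chern class is $\frac12K_X-\frac12r_kL$. For $x\in X(\Q)$, let
$\Lambda_k(x)$ be the lattice of this fibre, with the rescaled real norm
$$
|\gamma|=\|\gamma\|_\infty H_L(x)^{-1/2}.
$$
Then Lemma \ref{bundles}(i) gives
\begin{equation}\label{det}
\vol(\Lambda_k(x))\asymp H(x)^{-1/2}.
\end{equation}
The exponent here does not depend on $k$.

Let $\gamma$ be a primitive vector of $\Lambda_k(x)$. Because $\mc A$ is
generically a division algebra, $\gamma$ is injective. This is the only
use that we make of the hypothesis $\alpha\neq 0$. The image of $\gamma$ is
an ideal $I\in Q_m(\Q)$, where $m=4k(g-1)$. It is isomorphic to
$\mc V_x\otimes\omega^{-k}$, and hence determines $x$. Its norm $D$ lies in
the linear system $|\omega^{2k}|$. This is a projective space of dimension
$(4k-1)(g-1)-1$, and we now write $H(D)$ for the standard height on it.

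\begin{lem}\label{transfer}
With this notation we have the following estimates, in which the implied
constants may depend on $k$.
\begin{enumerate}
\item[(i)] $|\gamma|\gg 1$ and $H(I)\ll(H(x)|\gamma|)^{O(1)}$.
\item[(ii)] $H_\delta(I)\ll H(x)\big(|\gamma|^2/H(D)\big)^{r_{k+2}}$.
\item[(iii)] $\theta(\mc G_I^\vee)\ll
\#\{\gamma'\in\Lambda_{k+1}(x):|\gamma'|\leq|\gamma|\}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\bfP(\mc E_k)$ be the bundle of lines in $\mc E_k$. Taking images
defines a morphism to $Q_m$ on the open subset of injective homomorphisms.
Choose a smooth projective variety $Z$, mapping birationally to
$\bfP(\mc E_k)$ and isomorphically over this subset, on which the map to
$Q_m$ is everywhere defined. The composite $Z\rightarrow C^{(m)}$ takes
values in $|\omega^{2k}|$. Let $z\in Z(\Q)$ correspond to $(x,\gamma)$.

On $Z\times C$ there is a tautological homomorphism
$$
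\mc W=\mc V\otimes\omega^{-k}\otimes\mc O_{\bfP(\mc E_k)}(-1)
\longrightarrow\mc A.
$$
Its composite with $\mc A\rightarrow\mc A/\mc I$ vanishes over a dense open
subset of $Z$. Since $\mc A/\mc I$ is flat over $Z$, it vanishes
identically. We thus have a homomorphism
$$
\phi:\mc W\rightarrow\mc I,
$$
which is an isomorphism over $z$.

Each of $\Nrd\mc W$ and $\Nrd\mc I$ is the product of $\omega^{-2k}$ with a
line bundle on $Z$. These line bundles are respectively
$$
L_1=L\otimes\mc O_{\bfP(\mc E_k)}(-2),\qquad
L_2=\mc O_{|\omega^{2k}|}(-1).
$$
As $\gamma$ is primitive, we have
$$
H_{L_1}(z)\asymp|\gamma|^{-2},\qquad H_{L_2}(z)\asymp H(D)^{-1}.
$$
The reduced norm of $\phi$ is a homomorphism $L_1\rightarrow L_2$ which is
non-zero at $z$. Lemma \ref{bundles} now gives $|\gamma|^2\gg H(D)\geq 1$.
The bound for $H(I)$ holds because $I$ is the image of $(x,\gamma)$ under a
rational map which is regular there. This proves (i).

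For (ii) we use the homomorphism
$$
f_*(\mc W\otimes\omega^{2k+2})\rightarrow f_*(\mc I\otimes\omega^{2k+2})
$$
induced by $\phi$. On the left, $H^1$ vanishes on every fibre by
(\ref{vanish}). The same is true on the right, since each fibre of
$\mc I\otimes\omega^{2k+2}$ contains a copy of $\mc A\otimes\omega^2$ with
finite colength. Both sides are therefore vector bundles of rank
$r=r_{k+2}$, and the map is an isomorphism at $z$. Lemmas \ref{bundles} and
\ref{grr} yield
$$
H(x)^{-1/2}|\gamma|^{-r}\ll H_\delta(I)^{-1/2}H(D)^{-r/2},
$$
which is (ii).

Since the global sections of $\mc A$ are scalars, a proper ideal has no
non-zero global section. The cohomology sequence of
$\mc I\subset\mc A$ is therefore an exact sequence of vector bundles
$$
0\rightarrow\mc O\rightarrow\mc G\rightarrow R^1f_*\mc I\rightarrow
H^1(C,\mc A)\otimes\mc O\rightarrow 0.
$$
By Serre duality, the dual of $R^1f_*\mc I$ is
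$\mc J=f_*(\mc I^\vee\otimes\omega)$. Applying Lemma \ref{bundles}(iii) to
the dual sequence, we find that $\theta(\mc G_I^\vee)\ll\theta(\mc J_I)$.
The dual of $\phi$ induces a homomorphism
$$
\mc J\rightarrow f_*(\mc W^\vee\otimes\omega)
=\mc E_{k+1}\otimes\mc O_{\bfP(\mc E_k)}(1)
$$
on $Z$, which is an isomorphism at $z$. The fibre at $z$ of the last bundle
is $\Lambda_{k+1}(x)$, with its norm divided by $|\gamma|$. Part (iii)
follows from Lemma \ref{bundles}(ii).
\end{proof}

It remains to choose $k$ and $\gamma$. Fix a large integer $h$, on which
the implied constants may now depend. Let $H(x)\leq B$, and let
$\ell_k$ be the length of a shortest non-zero vector in $\Lambda_k(x)$. By
(\ref{mink}), (\ref{det}) and Lemma \ref{transfer}(i), we have
\begin{equation}\label{short}
1\ll\ell_k\ll B^{1/(2r_k)}\qquad(h\leq k\leq 2h).
\end{equation}
The product of the ratios $\ell_k/\ell_{k+1}$ for $h\leq k<2h$ is
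$\ell_h/\ell_{2h}\ll B^{1/(2r_h)}$. Hence there is a value of $k$ in this
range, depending on $x$, for which
$$
\ell_k/\ell_{k+1}\ll B^{1/(2hr_h)}.
$$
We take $\gamma$ to be a shortest non-zero vector in $\Lambda_k(x)$. Since
$r_{k+1}\leq r_{2h}\leq 3r_h$, it follows from Lemma \ref{transfer}(iii)
and (\ref{mink}) that
$$
\theta(\mc G_I^\vee)\ll(1+\ell_k/\ell_{k+1})^{r_{k+1}}\ll B^{2/h}.
$$
Moreover $H(I)\ll B^{O(1)}$, by Lemma \ref{transfer}(i). Finally, we have
$$
\frac{r_{k+2}}{2r_k}=\frac12+\frac{2}{2k-1}\leq\frac12+\frac2h,
$$
so that Lemma \ref{transfer}(ii) and (\ref{short}) give
$$
H_\delta(I)^{1/2}\ll B^{1+2/h}H(D)^{-r_{k+2}/2}.
$$

Recall that $k$ and $I$ determine $x$. By Lemma \ref{count}, the number of
points $x$ that give rise to a particular pair $k,D$ is
$$
\ll B^{1+4/h+\ve}H(D)^{-(4k+6)(g-1)}.
$$
The linear system $|\omega^{2k}|$ has $O(T^{(4k-1)(g-1)})$ rational points
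of height at most $T$, so the sum over $D$ converges. There are $h$ values
of $k$, and we conclude that
$$
\#\{x\in X(\Q):H(x)\leq B\}\ll B^{1+4/h+\ve}.
$$
On choosing $h>4/\ve$ we obtain Theorem \ref{moduli}, and with it Theorem
\ref{main}.

\end{document}
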